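\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\newtheorem{corAlph}[thmAlph]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{ques*}{Question}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Haus}{{\mathrm{Haus}}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
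\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}

\title[Amenable-by-hyperbolic groups]{Quasi-isometries of amenable-by-hyperbolic groups:\\ Couplings and discretisability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a finitely generated group with an amenable normal subgroup $A$ such that $Q=G/A$ is a product of non-elementary hyperbolic groups. Assume that the outer action of each factor on $A$ has infinite kernel, as is the case for direct products and central extensions. We show that quasi-isometries of $G$ coarsely preserve the cosets of $A$. We deduce that every finitely generated group quasi-isometric to $G$ has a commensurated subgroup coarsely equivalent to $A$ whose quotient space is quasi-isometric to $Q$. This extends Margolis's rigidity theorem for $\bbZ$-by-hyperbolic groups from cyclic kernels to arbitrary amenable kernels.
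\end{abstract}
\maketitle

\section{Introduction}
A basic question about a group extension is whether its kernel can be recovered from the large-scale geometry of the group. Margolis proved that it can when the kernel is infinite cyclic and the quotient is non-elementary hyperbolic: the class of $\bbZ$-by-hyperbolic groups is closed under quasi-isometry \cite[Theorem A]{Mar22}. He also showed that a group quasi-isometric to a central extension of such a hyperbolic group by $\bbZ^n$ has a commensurated subgroup $\bbZ^n$ with hyperbolic quotient space \cite[Theorem J]{Mar22}. In this article we allow the kernel to be any amenable group.

\begin{defn*}
Let $G$ be a finitely generated group and let $A\vartriangleleft G$ be amenable. The pair $(G,A)$ is \emph{admissible} if:
\begin{enumerate}
\item $G/A=Q_1\times\dots\times Q_k$, where $k\geq1$ and each $Q_i$ is a non-elementary hyperbolic group;
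\item each of the homomorphisms $Q_i\to\Out(A)$ induced by conjugation has infinite kernel.
\end{enumerate}
\end{defn*}

Condition (2) is automatic for direct products and for central extensions. It also holds whenever $\Out(A)$ has no non-abelian free subgroup. We assume nothing about the growth, dimension or finiteness properties of $A$, which need not even be finitely generated.

A subgroup $B$ of a finitely generated group $\Gamma$ is \emph{commensurated} if it is commensurable to all of its conjugates. The \emph{quotient space} $\Gamma/B$ is then the locally finite graph obtained from a Cayley graph of $\Gamma$ by collapsing each left coset of $B$ to a vertex and discarding loops and repeated edges.

\begin{thmAlph}[Section \ref{sec:rigid}]\label{thm:A}
Let $(G,A)$ be an admissible pair, let $\Gamma$ be a finitely generated group, and let $f:\Gamma\to G$ be a quasi-isometry. Then $\Gamma$ has an amenable commensurated subgroup $B$ such that:
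\begin{enumerate}
\item $\sup_{\gamma\in\Gamma}d_\Haus(f(\gamma B),f(\gamma)A)<\infty$. In particular, if $A$ is finitely generated, then $B$ is finitely generated and quasi-isometric to $A$.
\item $\Gamma/B$ is quasi-isometric to $G/A$.
\item For every $\gamma\in\Gamma$, the subgroup $B\cap\gamma B\gamma^{-1}$ has the same index in $B$ as in $\gamma B\gamma^{-1}$.
\end{enumerate}
\end{thmAlph}

This answers \cite[Question 1]{Mar22} for admissible pairs. When $A\cong\bbZ$ and $k=1$ it gives back \cite[Theorem A]{Mar22}; see Remark \ref{rem:Z}.

Several other special cases were known. Kleiner--Leeb treated products of a nilpotent Lie group with a symmetric space \cite{KL01}. Mosher--Sageev--Whyte treated coarse Poincar\'e duality kernels with virtually free quotient \cite{MSW03}, and Margolis extended this to infinite-ended quotients under finiteness hypotheses \cite{Mar21}. These last two results do not need condition (2).

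\subsection*{Fibre-preserving quasi-isometries}
The main step towards Theorem \ref{thm:A} is the following.

\begin{thmAlph}[Theorem \ref{thm:fibre}]\label{thm:B}
Let $(G,A)$ and $(G',A')$ be admissible pairs. Every quasi-isometry $f:G\to G'$ satisfies
\[\sup_{g\in G}d_\Haus(f(gA),f(g)A')<\infty,\]
and hence induces a quasi-isometry $G/A\to G'/A'$.
\end{thmAlph}

Earlier results of this kind rely on the topology of the fibre. The theorem of Kapovich--Kleiner--Leeb \cite{KKL98}, which is the starting point in \cite{Mar22}, applies to direct products in which the asymptotic cones of the fibre are homeomorphic to $\bbR^n$. The arguments in \cite{MSW03,Mar21}, and Whyte's argument described in \cite[\S2]{Mos03}, use Poincar\'e duality in the fibre. They also need the base to branch, which excludes $\bbH^2$. These results therefore do not apply to $\mathrm{Sol}\times\bbH^2$, or to the product of a lamplighter group with a free group. Both examples are covered by the next corollary.

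\begin{corAlph}\label{cor:C}
Let $A$ and $A'$ be finitely generated amenable groups, and let $Q$ and $Q'$ be non-trivial finite products of non-elementary hyperbolic groups.
\begin{enumerate}
\item $A\times Q$ is quasi-isometric to $A'\times Q'$ if and only if $A$ is quasi-isometric to $A'$ and $Q$ is quasi-isometric to $Q'$.
\item Every finitely generated group quasi-isometric to $A\times Q$ has a finitely generated commensurated subgroup quasi-isometric to $A$, with quotient space quasi-isometric to $Q$.
\end{enumerate}
\end{corAlph}

Rigidity theorems for $A$ now identify this subgroup. If $A$ is a lattice in $\mathrm{Sol}$, then the subgroup is virtually a lattice in $\mathrm{Sol}$ by Eskin--Fisher--Whyte \cite{EFW13}. If $A$ is polycyclic, then it is virtually polycyclic by the recent preprint \cite{OAI26}.

For many kernels no assumption on the action is needed. The following applies, for example, to solvable Baumslag--Solitar groups and to lattices in $\mathrm{Sol}$.

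\begin{corAlph}\label{cor:D}
Let $A$ be either $\bbZ^2$ or a finitely generated amenable group such that $\Out(A)$ has no non-abelian free subgroup. Let $G$ be any extension with kernel $A$ and non-elementary hyperbolic quotient $Q$. Every finitely generated group quasi-isometric to $G$ has a finitely generated commensurated subgroup quasi-isometric to $A$, with quotient space quasi-isometric to $Q$.
\end{corAlph}

\subsection*{The role of the hypotheses}
Exchanging the factors of $F_2\times F_2$ shows that Theorem \ref{thm:B} fails for non-amenable kernels, and exchanging those of $\bbZ\times\bbZ$ shows that it fails for elementary quotients. The subgroup $B$ in Theorem \ref{thm:A} cannot always be chosen normal, even when $G=\bbZ^2\times F_2$, by the examples of Leary--Minasyan \cite{LM21}. We have not been able to remove condition (2), nor to show that it is necessary.

\begin{ques*}
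Do Theorems \ref{thm:A} and \ref{thm:B} hold without condition (2)? Do they hold for $\bbZ^n\rtimes Q$, where $Q\leq\GL_n(\bbZ)$ is a closed hyperbolic surface group?
\end{ques*}

\subsection*{Couplings and random walks}
We prove Theorem \ref{thm:B} by studying the compact space of normalised bi-Lipschitz bijections $G\to G'$, on which $G$ and $G'$ act with the same orbits. This is a form of Gromov's topological coupling. Shalom \cite{Sha04} used invariant measures on couplings to study amenable groups, and this is also the first step in \cite{OAI26}. Our groups are not amenable, so we work with measures that are invariant only under $A$ or under $A'$.

We first use $\ell^p$-cohomology to show that each $A$-invariant measure is absolutely continuous with respect to an $A'$-invariant one. This step is modelled on the use of commuting subgroups by Monod--Shalom \cite{MS06} in bounded cohomology, and on the vanishing theorems of Bourdon--Martin--Valette \cite{BMV05} in degree one.

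We then take a random walk on the centraliser of $A$ and push it into a hyperbolic factor of $G'/A'$. Push-forwards of random walks by quasi-isometries were studied by Goldsborough--Sisto \cite{GS21}. The comparison of measures implies that our walk has positive Busemann drift for every stationary measure. A standard compactness argument, as in \cite{BQ16}, turns this into an estimate that holds for every bijection and every starting point. Two copies of the walk started in the same coset of $A$ stay a bounded distance apart, and the estimate shows that this is only possible if their images start close together.

Theorem \ref{thm:B} gives a quasi-action of $\Gamma$ on $G/A$. We obtain $B$ by showing that this quasi-action is discretisable, using Margolis's topological completions. The growth estimates used at this stage in \cite{KL01,Mar22} require a fibre of polynomial growth. We replace them with an invariant mean, following an idea of Carri\`ere--Ghys \cite{CG85} and using a theorem of Breuillard--Gelander \cite{BG03}.

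\subsection*{Outline}
Section \ref{sec:prelim} fixes notation and lists the results we quote. Section \ref{sec:coh} contains two cohomological lemmas, which are used in Section \ref{sec:coupling} to compare invariant measures. Theorem \ref{thm:B} is proved in Section \ref{sec:drift}. Theorem \ref{thm:A} and the corollaries are proved in Section \ref{sec:rigid}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Admissible pairs}
Given an admissible pair $(G,A)$, we write $Q=G/A$ and let $\pi:G\to Q$ and $\pi_i:G\to Q_i$ be the projections. We fix a lift $\tilde q\in G$ of each $q\in Q$.

\begin{lem}\label{lem:commuting}
There are normal subgroups $N_1,\dots,N_k\vartriangleleft G$ such that $A,N_1,\dots,N_k$ pairwise commute, and each $N_i$ contains a free subgroup $\Phi_i$ of rank two.
\end{lem}
\begin{proof}
Let $C_i$ be the set of elements of $\pi^{-1}(Q_i)$ that centralise $A$. This is a normal subgroup of $G$, and $\pi(C_i)$ is the kernel of $Q_i\to\Out(A)$. An infinite normal subgroup of a non-elementary hyperbolic group contains a non-abelian free subgroup. Hence so do $C_i$ and $N_i\coloneqq[C_i,C_i]$. If $i\neq j$, then $[C_i,C_j]$ lies in $A$ and so commutes with $C_i$. The three subgroups lemma gives $[N_i,C_j]=1$.
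\end{proof}

Let $\lambda_i$ be the uniform probability measure on a free basis of $\Phi_i$ together with its inverses. We write $(w^i_n)_{n\geq0}$ for the right random walk with step distribution $\lambda_i$ and $w^i_0=1$. By Kesten's theorem \cite{Kes59}, $\lambda_i$ has norm $\sqrt3/2$ in the regular representation of $G$.

We choose a finite generating set of $G$ containing the supports of the $\lambda_i$, and use its image to generate each $Q_i$. Thus $|w_n^i|\leq n$ and each $\pi_i$ is $1$-Lipschitz. The corresponding objects for a second pair $(G',A')$ are marked with a prime.

The group $G$ is non-amenable, so the following theorem applies to it and to every group quasi-isometric to it.

\begin{thm}[\cite{Why99}]\label{thm:whyte}
A quasi-isometry between non-amenable finitely generated groups is at bounded distance from a bi-Lipschitz bijection.
\end{thm}

\subsection{Hyperbolic groups}
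Let $\Lambda$ be a non-elementary hyperbolic group with a word metric. For $q\in\Lambda$, set $h_q(x)=d(q,x)-|q|$. The \emph{horofunction compactification} $\overline\Lambda$ is the closure of $\{h_q\mid q\in\Lambda\}$ under pointwise convergence. It is compact and metrisable, and $\Lambda$ acts on it by $(qh)(x)=h(q^{-1}x)-h(q^{-1})$. We write $(x|y)_q$ for the Gromov product, and use the following facts.

\begin{enumerate}[(H1)]
\item\label{H1} If $(x_n)$ has bounded steps and $|x_n|/n\to\sigma>0$, then $(x_n)$ converges to some $\eta\in\partial\Lambda$, and $x_n$ is at distance $o(n)$ from a geodesic ray from $1$ to $\eta$ \cite[Theorem 7.2]{Kai00}.
\item\label{H2} The map $h_q\mapsto q$ extends to a continuous equivariant map $\xi:\overline\Lambda\to\Lambda\cup\partial\Lambda$ \cite{WW05}. Since $h_q(x)=|x|-2(q|x)_1$, it follows that $h(x_n)-|x_n|$ is bounded whenever $x_n\to\eta\in\partial\Lambda$ and $\eta\neq\xi(h)$.
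\item\label{H3} For all sufficiently small $\epsilon>0$, all $n\geq1$ and all $q,x_0,\dots,x_n\in\Lambda$,
\[e^{-\epsilon(x_0|x_n)_q}\leq2\sum_{t=1}^ne^{-\epsilon(x_{t-1}|x_t)_q}.\]
\item\label{H4} Fix a sufficiently large $r$. Call $q$ a \emph{centre} of a triple of distinct boundary points if it is within $r$ of all three sides of some ideal triangle with those vertices. The set of centres of a triple is non-empty and has uniformly bounded cardinality.
\item\label{H5} The reduced cohomology $\overline H{}^1(\Lambda,\ell^p(\Lambda))$ is non-zero for all sufficiently large finite $p$ \cite{BP03}.
\end{enumerate}

Fact \ref{H3} is the usual estimate behind the construction of visual metrics. It follows by induction on $n$: split the chain at the step where the partial sums pass half of the total, and apply the four-point condition twice, with $e^{2\epsilon\delta}\leq2$.

\subsection{Quasi-actions and topological groups}
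We follow the terminology of \cite{Mar22}. Suppose $\Gamma$ quasi-acts on a metric space. A subset of $\Gamma$ is \emph{bounded} if its quasi-orbits are bounded. A \emph{coarse stabiliser} is a bounded subgroup $B$ such that each bounded subset meets only finitely many left cosets of $B$. A \emph{topological completion} is a homomorphism $\rho:\Gamma\to\hat\Gamma$ to a locally compact group, with dense image, such that $T\subseteq\Gamma$ is bounded exactly when $\rho(T)$ is relatively compact.

The following results are needed only in Section \ref{sec:rigid}.

\begin{enumerate}[(Q1)]
\item\label{Q1} Suppose $\Gamma$ quasi-acts coboundedly on a product $Q_1\times\dots\times Q_k$ of non-elementary hyperbolic groups. Then a finite index subgroup of $\Gamma$ quasi-acts coboundedly on each $Q_i$ so that the projections are coarsely equivariant \cite[Theorem B]{KKL98}; see also \cite[\S2.3]{Mar22}.
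\item\label{Q2} A cobounded quasi-action of $\Gamma$ on a non-elementary hyperbolic group has a topological completion $\rho:\Gamma\to\hat\Gamma$. The group $\hat\Gamma$ is compactly generated, and the quasi-action is quasi-conjugate to the action of $\Gamma$ on $\hat\Gamma$ by left translations. The same is true of the quotient of $\hat\Gamma$ by a compact normal subgroup \cite[Theorem D and \S4.1]{Mar22}.
\item\label{Q3} A non-elementary locally compact hyperbolic group has a maximal compact normal subgroup. Suppose that this subgroup is trivial and that the group is unimodular. Then the group has trivial amenable radical, and is either a Lie group or totally disconnected \cite{CCMT15}; see the summary in \cite[\S5]{Mar22}.
\item\label{Q4} Suppose a cobounded quasi-action of $\Gamma$ on a quasi-geodesic space $X$ has a coarse stabiliser $B$. Then $B$ is commensurated and the quasi-action is quasi-conjugate to the action on $\Gamma/B$ \cite[Proposition E]{Mar22}. Such a quasi-action is called \emph{discretisable}.
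\item\label{Q5} Every dense subgroup of a non-trivial connected semisimple real Lie group contains a dense free subgroup \cite{BG03}.
\end{enumerate}

\section{Cohomology and commuting subgroups}\label{sec:coh}
In this section we prove one vanishing and one non-vanishing result. Except in the appeal to \ref{H5}, cohomology means ordinary cohomology of discrete groups. We regard finitely supported measures as elements of the real group ring. Recall that if $N\vartriangleleft\Gamma$, then an element of $\Gamma$ centralising $N$ acts on $H^*(N,V)$ only through its action on the coefficients.

\begin{lem}\label{lem:vanish}
Let $N_1,\dots,N_k$ be pairwise commuting normal subgroups of a group $\Gamma$, where $k\geq0$. Let $\lambda_i$ be a finitely supported probability measure on $N_i$, and let $V$ be an $\bbR\Gamma$-module on which each $1-\lambda_i$ is invertible.
\begin{enumerate}
\item $H^n(\Gamma,V)=0$ for $n<k$.
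\item If $N_0\vartriangleleft\Gamma$ commutes with $N_1,\dots,N_k$ and $V^{N_0}=0$, then $H^k(\Gamma,V)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on $k$, the case $k=0$ being clear. Consider the $\Gamma/N_k$-modules $W_b=H^b(N_k,V)$. For $i<k$, the operator $1-\lambda_i$ is an automorphism of the $N_k$-module $V$, so it is invertible on each $W_b$. Since $1-\lambda_k$ is injective on $V$, we have $W_0=0$. By induction, $H^a(\Gamma/N_k,W_b)=0$ for $a<k-1$. The Lyndon--Hochschild--Serre spectral sequence now gives (1), and shows that
\[H^k(\Gamma,V)\cong H^{k-1}(\Gamma/N_k,W_1).\]
To prove (2) by induction, it suffices to check that $W_1^{N_0}=0$.

Adding the coboundary of $v\in V$ to a cocycle $c:N_k\to V$ changes $\sum_s\lambda_k(s)c(s)$ by $(\lambda_k-1)v$. Hence each class in $W_1$ has a unique representative with $\sum_s\lambda_k(s)c(s)=0$. The action of $N_0$ preserves this normalisation. The normalised representative of an $N_0$-invariant class therefore takes values in $V^{N_0}=0$.
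\end{proof}

\begin{lem}\label{lem:nonvanish}
Let $(G,A)$ be an admissible pair, and let $G$ act on $\ell^p(Q)$ by $(gv)(q)=v(q\pi(g))$. Then $H^k(G,\ell^p(Q))\neq0$ for some $1<p<\infty$.
\end{lem}
\begin{proof}
By \ref{H5}, we can choose $p$ and classes $b_i\in H^1(Q_i,\ell^p(Q_i))$ that are non-zero in reduced cohomology. A cocycle is determined by its values on a finite generating set $S_i$ of $Q_i$. By the Hahn--Banach theorem, some continuous functional on $\ell^p(Q_i)^{S_i}$ vanishes on coboundaries but not on $b_i$. Such a functional is a $1$-cycle, and defines a class $\theta_i\in H_1(Q_i,\ell^p(Q_i)^*)$ with $\langle b_i,\theta_i\rangle\neq0$. The cross products
\[b_1\times\dots\times b_k\in H^k(Q,\ell^p(Q)),\qquad\theta_1\times\dots\times\theta_k\in H_k(Q,\ell^p(Q)^*)\]
pair to $\pm\prod_i\langle b_i,\theta_i\rangle$. Thus $H^k(Q,\ell^p(Q))\neq0$.

The subgroup $\Phi_i\cap A$ is central in $\Phi_i$, so $\pi$ is injective on $\Phi_i$. Kesten's theorem and interpolation then show that $\lambda_i$ has norm less than $1$ on $\ell^p(Q)$. As $N_i$ centralises $A$, it follows that $1-\lambda_i$ is invertible on $H^b(A,\ell^p(Q))$ for every $b$. Lemma \ref{lem:vanish}(1), applied to the subgroups $\pi(N_i)\vartriangleleft Q$, gives $H^a(Q,H^b(A,\ell^p(Q)))=0$ for $a<k$. The spectral sequence of $A\vartriangleleft G$ now yields $H^k(G,\ell^p(Q))\cong H^k(Q,\ell^p(Q))$.
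\end{proof}

\section{Couplings and invariant measures}\label{sec:coupling}
We fix admissible pairs $(G,A)$ and $(G',A')$, with $k$ and $k'$ hyperbolic factors respectively. The main result of this section is Proposition \ref{prop:ac}, which is a measurable version of Theorem \ref{thm:B}.

\subsection{Couplings}
\begin{defn}
A \emph{coupling} is a non-empty compact metrisable space $Y$ with a continuous right action of $G$ and a continuous map $\alpha:Y\times G\to G'$ such that:
\begin{enumerate}
\item $\alpha(y,gh)=\alpha(y,g)\alpha(yg,h)$ for all $y\in Y$ and $g,h\in G$;
\item there is an $L$ such that every $\alpha(y,\cdot):G\to G'$ is an $L$-bi-Lipschitz bijection.
\end{enumerate}
\end{defn}

Let $\alpha'(y,\cdot)$ be the inverse of $\alpha(y,\cdot)$. Then $y*g'\coloneqq y\,\alpha'(y,g')$ is a continuous right action of $G'$ with the same orbits as $G$, and $\alpha'$ is a continuous cocycle for it. The notion of a coupling is therefore symmetric in $G$ and $G'$. We set $\phi=\pi'\circ\alpha$ and $\phi_l=\pi'_l\circ\alpha$, so that $|\phi_l(y,g)|\leq L|g|$.

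\begin{exmp}\label{ex:Z}
Let $Z_L$ be the set of $L$-bi-Lipschitz bijections $z:G\to G'$ with $z(1)=1$. It is compact in the topology of pointwise convergence, since balls in $G$ and $G'$ are finite. If it is non-empty, it is a coupling with $(zg)(x)=z(g)^{-1}z(gx)$ and $\alpha(z,g)=z(g)$.
\end{exmp}

\begin{exmp}\label{ex:skew}
Let $Y$ be a coupling and let $W$ be a non-empty compact metrisable $Q'$-space. Then $Y\times W$ is a coupling with action $(y,w)g=(yg,\phi(y,g)^{-1}w)$ and the cocycle inherited from $Y$. Here $(y,w)*g'=(y*g',\pi'(g')^{-1}w)$, so $A'$ does not move the second coordinate.
\end{exmp}

Let $\mu$ be an $A$-invariant probability measure on a coupling $Y$. Such measures exist because $A$ is amenable. The translate $\mu g$ depends only on $\pi(g)$. Define
\[\Omega=Y\times Q,\qquad m=\sum_{q\in Q}\mu\tilde q\otimes\delta_q.\]
The action $(y,q)g=(yg,q\pi(g))$ of $G$ preserves $m$. The group $G'$ acts on $\Omega$ with the same orbits, by $(y,q)*g'=(y,q)\alpha'(y,g')$. Each element of $G'$ acts piecewise by finitely many elements of $G$, so $G'$ also preserves $m$. Both groups act on the left on functions on $\Omega$ by precomposition.

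\begin{lem}\label{lem:gap}
Each $\lambda'_j$ has norm at most $\sqrt3/2$ on $L^2(\Omega,m)$, and norm less than $1$ on $L^p(\Omega,m)$ for $1<p<\infty$.
\end{lem}
\begin{proof}
Let $v$ be a bounded measurable function supported in $Y\times E$, where $E\subseteq Q$ is finite. Write $\tilde E=\{\tilde q\mid q\in E\}$. Given a finite set $K\subseteq A$ and $y\in Y$, define $v_y\in\ell^2(G')$ by
\[v_y(\alpha(y,x))=\begin{cases}v(yx,\pi(x))&\text{if }x\in K\tilde E,\\0&\text{otherwise.}\end{cases}\]
For fixed $x$, the map $y\mapsto(yx,\pi(x))$ sends $\mu$ to the restriction of $m$ to $Y\times\{\pi(x)\}$. Hence $\int\|v_y\|^2\,d\mu=|K|\,\|v\|^2$.

Fix $s\in G'$. For $x=a\tilde q\in K\tilde E$, put $g=\alpha'(yx,s)$. Then $|g|\leq L|s|$, and
\[\alpha(y,x)s=\alpha(y,xg),\qquad(yx,\pi(x))*s=(yxg,\pi(xg)).\]
Therefore $v_y(\alpha(y,x)s)=v((yx,\pi(x))*s)$ unless $xg\in A\tilde E\setminus K\tilde E$. In that exceptional case $ac\notin K$ for some $c$ in a finite subset of $A$ that depends only on $E$, $s$ and $L$. As $K$ runs through a right F\o lner sequence of $A$, the number of exceptional $x$ is thus $o(|K|)$, uniformly in $y$. It follows that
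\[\int\langle sv_y,v_y\rangle\,d\mu=|K|\,\langle sv,v\rangle+o(|K|).\]
Applying Kesten's theorem to each $v_y$ gives $|\langle\lambda_j'v,v\rangle|\leq\frac{\sqrt3}2\|v\|^2$. Such functions $v$ are dense and $\lambda_j'$ is self-adjoint, which proves the first claim. The second follows by interpolation, since $\lambda'_j$ has norm at most $1$ on $L^1$ and $L^\infty$.
\end{proof}

Exchange the roles of $G$ and $G'$ in Lemma \ref{lem:gap}, and pair $\lambda_i^n\mathbf 1_{Y\times\{q\}}$ with $\mathbf 1_{Y\times\{1\}}$. This shows that every finite $A'$-invariant measure $\mu'$ on $Y$ satisfies
\begin{equation}\label{eq:return}
\int_Y\bbP\big(\phi(y,w^i_n)=q\big)\,d\mu'(y)\leq\Big(\frac{\sqrt3}2\Big)^n\mu'(Y)\qquad\text{for all }q\in Q'.
\end{equation}

\subsection{Comparison of invariant measures}
The measures we construct in Section \ref{sec:drift} are invariant under $A$, whereas \eqref{eq:return} concerns $A'$. The next proposition lets us pass from one to the other.

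\begin{prop}\label{prop:ac}
Let $Y$ be a coupling. Then $k=k'$, and every $A$-invariant probability measure $\mu$ on $Y$ is absolutely continuous with respect to an $A'$-invariant probability measure.
\end{prop}
\begin{proof}
Construct $(\Omega,m)$ from $\mu$ as above, and take $p$ as in Lemma \ref{lem:nonvanish}. Let $S\subseteq\Omega$ be any $G$-invariant set of positive measure, and put $V=L^p(S,m)$. The slices $S\cap(Y\times\{q\})$ all have the same finite positive measure. Averaging over these slices is a $G$-equivariant projection from $V$ onto a copy of $\ell^p(Q)$. Hence $H^k(G,V)\neq0$.

We claim that $H^*(G,V)\cong H^*(G',V)$. A homogeneous $n$-cochain of $G$ is determined by its values on tuples $(1,x_1,\dots,x_n)$. We may thus regard it as an arbitrary family of functions $c(\,\cdot\,;x_1,\dots,x_n)\in V$, with coboundary
\begin{multline*}
\delta c(\omega;x_1,\dots,x_{n+1})=c(\omega x_1;x_1^{-1}x_2,\dots,x_1^{-1}x_{n+1})\\
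+\sum_{t=1}^{n+1}(-1)^tc(\omega;x_1,\dots,\widehat{x_t},\dots,x_{n+1}).
\end{multline*}
For $\omega=(y,q)$, define
\[c'(\omega;x'_1,\dots,x'_n)=c(\omega;\alpha'(y,x'_1),\dots,\alpha'(y,x'_n)).\]
These functions lie in $V$, because each $\alpha'(\cdot,x')$ takes finitely many values. The cocycle identity shows that $c\mapsto c'$ commutes with the coboundary, and the same construction with $\alpha$ gives an inverse. This proves the claim, so $H^k(G',V)\neq0$.

By Lemma \ref{lem:gap}, each $1-\lambda'_j$ is invertible on $V$. Lemma \ref{lem:vanish}(1) gives $k\geq k'$, so $k=k'$ by symmetry. Lemma \ref{lem:vanish}(2) then provides a non-zero $A'$-invariant function in $V$. Taking a superlevel set of its absolute value, we see that $S$ contains an $A'$-invariant set of finite positive measure.

Let $\Omega_0$ be the essential union of all $A'$-invariant subsets of $\Omega$ of finite measure. Since $A'$ is normal in $G'$, the set $\Omega_0$ is $G'$-invariant up to a null set, and hence $G$-invariant up to a null set. If its complement had positive measure, we could take that complement as $S$ and obtain a contradiction. Thus $\Omega$ is covered, up to a null set, by $A'$-invariant sets $S_1,S_2,\dots$ of finite positive measure. Let $\mu'$ be the projection to $Y$ of
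\[\sum_{n\geq1}2^{-n}\frac{m|_{S_n}}{m(S_n)}.\]
This is an $A'$-invariant probability measure. As $\mu$ is the projection of $m|_{Y\times\{1\}}$, we have $\mu\ll\mu'$.
\end{proof}

\subsection{Random walks avoid prescribed directions}
Let $W_l$ be the compact metrisable space of subsets of $\partial Q'_l$ with at most two elements, the empty set being an isolated point. For $\Xi\in W_l$, let $R(\Xi)\subseteq Q_l'$ consist of $1$ and the vertices of all geodesic rays from $1$ to points of $\Xi$. By hyperbolicity, $R(\Xi)$ meets each sphere about $1$ in a uniformly bounded number of points.

\begin{lem}\label{lem:avoid}
Let $\mu$ be an $A$-invariant probability measure on a coupling $Y$. For $1\leq l\leq k$, let $\Xi_l:Y\to W_l$ be a measurable map such that $\Xi_l(y)=\phi_l(y,a)\Xi_l(ya)$ for all $a\in A$ and almost all $y$. Then for every $i$ and $\mu$-almost every $y$, almost surely
\[\liminf_{n\to\infty}\frac1n\max_l d\big(\phi_l(y,w^i_n),R(\Xi_l(y))\big)>0.\]
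\end{lem}
\begin{proof}
Put $W=\prod_lW_l$, and let $\hat\mu$ be the image of $\mu$ under $y\mapsto(y,(\Xi_l(y))_l)$. This is an $A$-invariant measure on the coupling $Y\times W$ of Example \ref{ex:skew}. By Proposition \ref{prop:ac}, $\hat\mu\ll\hat\mu'$ for some $A'$-invariant probability measure $\hat\mu'$ on $Y\times W$.

For $\zeta=(\zeta_l)\in W$, set
\[E_n(\zeta)=\{(q_l)\in Q'\mid |q_l|\leq Ln\text{ and }d(q_l,R(\zeta_l))\leq\epsilon n\text{ for all }l\}.\]
If $\epsilon>0$ is small enough, then $|E_n(\zeta)|\leq(11/10)^n$ for all large $n$, uniformly in $\zeta$. For each $q\in Q'$, the set $Y\times\{\zeta\mid q\in E_n(\zeta)\}$ is $A'$-invariant. Applying \eqref{eq:return} to the restriction of $\hat\mu'$ to this set and summing over $q$, we obtain
\[\int\bbP\big(\phi(y,w^i_n)\in E_n(\zeta)\big)\,d\hat\mu'(y,\zeta)\leq\Big(\frac{\sqrt3}2\Big)^n\int|E_n(\zeta)|\,d\hat\mu'(y,\zeta).\]
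The right-hand side is summable, as $11\sqrt3<20$. By the Borel--Cantelli lemma, for $\hat\mu'$-almost every $(y,\zeta)$, almost surely $\phi(y,w_n^i)\notin E_n(\zeta)$ for all large $n$. The same then holds for $\hat\mu$-almost every $(y,\zeta)$. Since $|\phi_l(y,w^i_n)|\leq Ln$ always holds, the lemma follows.
\end{proof}

\section{Fibre-preserving quasi-isometries}\label{sec:drift}
In this section we prove Theorem \ref{thm:B}. By Theorem \ref{thm:whyte}, it is a consequence of the following uniform statement.

\begin{thm}\label{thm:fibre}
Let $(G,A)$ and $(G',A')$ be admissible pairs. For every $L$ there is a $D$ such that every $L$-bi-Lipschitz bijection $f:G\to G'$ satisfies $d_\Haus(f(gA),f(g)A')\leq D$ for all $g\in G$.
\end{thm}

Fix $L$ such that $Z_L$ is non-empty, and fix an index $j$. We work with the coupling $Y=Z_L\times\overline{Q'_j}$ given by Examples \ref{ex:Z} and \ref{ex:skew}. For $y=(z,h)$, define
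\[\beta(y,g)=h(\phi_j(y,g)).\]
This function is continuous, and satisfies $\beta(y,g_1g_2)=\beta(y,g_1)+\beta(yg_1,g_2)$ and $|\beta(y,g)|\leq|\phi_j(y,g)|\leq L|g|$.

Let $\mu$ be a probability measure on $Y$ and let $\kappa$ be a finitely supported probability measure on $G$. We write $\mu\kappa=\sum_g\kappa(g)\,\mu g$, and say that $\mu$ is \emph{$\kappa$-stationary} if $\mu\kappa=\mu$. The \emph{drift} is
\[\dr(\mu,\kappa)=\sum_g\kappa(g)\int_Y\beta(y,g)\,d\mu(y).\]
The cocycle identity gives
\begin{equation}\label{eq:additive}
\dr(\mu,\kappa_1\kappa_2)=\dr(\mu,\kappa_1)+\dr(\mu\kappa_1,\kappa_2).
\end{equation}
Finally, put $\lambda=\frac1k\sum_i\lambda_i$, and let $(w_n)$ be the right random walk from $1$ with step distribution $\lambda$. Every $w_n$ centralises $A$.

\subsection{Positivity of the drift}
\begin{prop}\label{prop:drift}
There is a $c>0$ such that $\dr(\mu,\lambda)\geq c$ for every $\lambda$-stationary probability measure $\mu$ on $Y$.
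\end{prop}
\begin{proof}
The $\lambda$-stationary probability measures form a non-empty compact convex set on which $\dr(\cdot,\lambda)$ is continuous and affine. Let $\mathcal M$ be the set of minimisers. It is enough to find one $\mu\in\mathcal M$ with positive drift.

\smallskip\noindent\underline{Choosing the measure.}
Let $\kappa$ be one of the $\lambda_i$, or the point mass at an element of $A$. Then $\kappa$ commutes with $\lambda$. So if $\mu$ is $\lambda$-stationary, then $\mu\kappa$ is too, and $\dr(\mu\kappa,\lambda)=\dr(\mu,\lambda)$ by \eqref{eq:additive}. Thus $A$ and the $\lambda_i$ preserve $\mathcal M$. By amenability of $A$ and the Markov--Kakutani theorem, they have a common fixed point in $\mathcal M$. Let $\mu$ be an extreme point of the set of common fixed points.

The group $G_0=A\Phi_1\cdots\Phi_k$ preserves the null sets of $\mu$, and it acts ergodically. Indeed, a $G_0$-invariant set of intermediate measure would express $\mu$ as a proper convex combination of two distinct measures fixed by $A$ and the $\lambda_i$. Both would lie in $\mathcal M$, contradicting extremality. The identities below hold for $\mu$-almost every $y$.

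\smallskip\noindent\underline{Speeds and hitting measures.}
Fix $i$ and $l$. Since $\mu$ is $\lambda_i$-stationary, Kingman's subadditive ergodic theorem shows that
\[\sigma_{il}=\lim_{n\to\infty}\frac1n|\phi_l(y,w_n^i)|\]
exists almost surely. We claim that it is constant. Let $s(y)$ be its expectation given $y$. Then $s(y)=\sum_g\lambda_i(g)s(yg)$, so stationarity gives $\sum_g\lambda_i(g)\int|s(yg)-s(y)|^2\,d\mu=0$. Hence $s$ is $\Phi_i$-invariant. The expectation of $\sigma_{il}$ given $y$ and the first $n$ steps is $s(yw^i_n)=s(y)$, so $\sigma_{il}=s(y)$ by martingale convergence.

If $g$ lies in $A$, or in $\Phi_{i'}$ with $i'\neq i$, then $g$ commutes with $w_n^i$. Therefore
\begin{equation}\label{eq:parallel}
\phi_l(y,g)\,\phi_l(yg,w^i_n)=\phi_l(y,w^i_n)\,\phi_l(yw^i_n,g),
\end{equation}
and the last factor has length at most $L|g|$. It follows that $s$ is $G_0$-invariant, hence constant.

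Suppose $\sigma_{il}>0$. By \ref{H1}, $\phi_l(y,w_n^i)$ converges almost surely to a point of $\partial Q_l'$. Let $\nu^{il}_y$ be the law of this point given $y$. Conditioning on the first step, and using \eqref{eq:parallel}, we obtain
\begin{equation}\label{eq:equivariant}
\nu_y^{il}=\sum_g\lambda_i(g)\,\phi_l(y,g)\nu^{il}_{yg},\qquad
\nu^{il}_y=\phi_l(y,g)\nu^{il}_{yg}\quad\text{for }g\in A\cup\bigcup_{i'\neq i}\Phi_{i'}.
\end{equation}
The first identity gives $\phi_l(y,g)\supp\nu^{il}_{yg}\subseteq\supp\nu_y^{il}$ for $g\in\supp\lambda_i$, and equality holds because $\lambda_i$ is symmetric. So $y\mapsto\supp\nu_y^{il}$ is $G_0$-equivariant. By ergodicity, the supports either almost all have at most two points or almost all have at least three. We say that $i$ \emph{branches in} $l$ if $\sigma_{il}>0$ and the second alternative holds.

\smallskip\noindent\underline{Each $i$ branches in some $l$.}
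Suppose that $i$ does not. Set $\Xi_l(y)=\supp\nu_y^{il}$ if $\sigma_{il}>0$, and $\Xi_l(y)=\emptyset$ otherwise. These maps satisfy the hypotheses of Lemma \ref{lem:avoid}. However, \ref{H1} shows that $d(\phi_l(y,w_n^i),R(\Xi_l(y)))=o(n)$ almost surely for every $l$, contradicting that lemma.

\smallskip\noindent\underline{If $i$ branches in $l$, then $\sigma_{i'l}=0$ for all $i'\neq i$.}
For $q\in Q'_l$, let $\tau_y(q)$ be the $(\nu_y^{il})^{\otimes3}$-measure of the set of triples of distinct points having $q$ as a centre. By \ref{H4}, the function $\tau_y$ is summable and non-zero. It therefore attains its maximum on a finite non-empty set $M(y)$. Put $r(y)=\max\{|q|\mid q\in M(y)\}$. By \eqref{eq:equivariant}, we have $M(y)=\phi_l(y,g)M(yg)$ for $g\in\Phi_{i'}$, so
\[|\phi_l(y,w_n^{i'})|\leq r(y)+r(yw_n^{i'}).\]
When $y$ has law $\mu$, so does $yw_n^{i'}$. Hence the right-hand side divided by $n$ tends to zero in probability, and $\sigma_{i'l}=0$.

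\smallskip\noindent\underline{Computing the drift.}
The last two steps show that the sets $\{l\mid i\text{ branches in }l\}$ are non-empty and pairwise disjoint. As $k=k'$, they are singletons and cover all indices. Let $i$ be the index that branches in $j$. Then $\sigma_{i'j}=0$ for $i'\neq i$, and $\sigma_{il}=0$ for $l\neq j$.

By \eqref{eq:additive} and stationarity, for every $i'$ and $n$ we have
\[\dr(\mu,\lambda_{i'})=\frac1n\int\bbE\,\beta(y,w_n^{i'})\,d\mu.\]
Bounded convergence gives $\dr(\mu,\lambda_{i'})=0$ for $i'\neq i$. Now apply Lemma \ref{lem:avoid} with $\Xi_j(z,h)=\{\xi(h)\}\cap\partial Q'_j$ and with $\Xi_l=\emptyset$ for $l\neq j$. Since $\sigma_{il}=0$ for $l\neq j$, the distance from $\phi_j(y,w^i_n)$ to $R(\Xi_j(y))$ grows linearly. By \ref{H1}, the limit of $\phi_j(y,w^i_n)$ is almost surely different from $\xi(h)$. Then \ref{H2} gives $\beta(y,w^i_n)/n\to\sigma_{ij}$ almost surely. We conclude that $\dr(\mu,\lambda)=\sigma_{ij}/k>0$.
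\end{proof}

\subsection{From drift to a uniform bound}
Because Proposition \ref{prop:drift} applies to all stationary measures, it yields an estimate at every point of $Z_L$.

\begin{cor}\label{cor:green}
For every sufficiently small $\epsilon>0$ there is a $C$ such that, for all $z\in Z_L$ and $q\in Q_j'$,
\[\sum_{n\geq0}\bbE\,e^{-\epsilon d(q,\phi_j(z,w_n))}\leq Ce^{-\epsilon|q|}.\]
\end{cor}
\begin{proof}
We first show that there is an $N\geq1$ with $\bbE\,\beta(y,w_N)\geq cN/2$ for all $y\in Y$. Otherwise, choose a point $y_N$ violating this inequality for each $N$, and put $\mu_N=\frac1N\sum_{n<N}\delta_{y_N}\lambda^n$. By \eqref{eq:additive}, $\dr(\mu_N,\lambda)<c/2$. Any weak-$*$ limit point of $(\mu_N)$ is $\lambda$-stationary and has drift at most $c/2$, contradicting Proposition \ref{prop:drift}.

Since $|\beta(y,w_N)|\leq LN$, expanding the exponential shows that
\[\theta\coloneqq\sup_y\bbE\,e^{-\epsilon\beta(y,w_N)}<1\]
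for all sufficiently small $\epsilon>0$. The cocycle identity and independence of the steps give $\bbE\,e^{-\epsilon\beta(y,w_n)}\leq e^{\epsilon LN}\theta^{\lfloor n/N\rfloor}$ for all $y$ and $n$. Now take $y=(z,h_q)$, for which $\beta(y,w_n)=d(q,\phi_j(z,w_n))-|q|$, and sum over $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibre}]
Replacing $f$ with $x\mapsto f(g)^{-1}f(gx)$, it suffices to bound $d_\Haus(z(A),A')$ uniformly over $z\in Z_L$. Fix $j$, and take $\epsilon$ small enough for both \ref{H3} and Corollary \ref{cor:green}.

Let $a\in A$ and put $o=\phi_j(z,a)=\pi'_j(z(a))$. Choose a vertex $q$ on a geodesic from $1$ to $o$ at distance at least $(|o|-1)/2$ from both endpoints. Consider the random paths
\[x_n=\phi_j(z,w_n),\qquad x_n'=o\,\phi_j(za,w_n),\]
which start at $1$ and $o$ respectively and have steps of length at most $L$. Since $a$ commutes with $w_n$, we have $x'_n=x_n\phi_j(zw_n,a)$, so $d(x_n,x_n')\leq L|a|$.

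Apply \ref{H3} to the chain $x_0,\dots,x_n,x_n',\dots,x_0'$. Using $(1|o)_q=0$ and the inequality $(x|x')_q\geq d(q,x)-d(x,x')$, we obtain
\[1\leq2e^{\epsilon L}\sum_{t\geq0}\big(e^{-\epsilon d(q,x_t)}+e^{-\epsilon d(q,x'_t)}\big)+2e^{\epsilon L|a|}e^{-\epsilon d(q,x_n)}.\]
Take expectations, and apply Corollary \ref{cor:green} to the pairs $(z,q)$ and $(za,o^{-1}q)$. The expectation of the last term tends to zero as $n\to\infty$, leaving
\[1\leq4Ce^{\epsilon L}e^{-\epsilon(|o|-1)/2}.\]
Thus $|o|$ is bounded independently of $z$ and $a$.

This holds for every $j$, so $\pi'(z(A))$ lies in a finite set independent of $z$. As $A'$ is normal, $z(A)$ lies in a uniform neighbourhood of $A'$. By symmetry, $z^{-1}(A')$ lies in a uniform neighbourhood of $A$, and the theorem follows.
\end{proof}

\section{Groups quasi-isometric to amenable-by-hyperbolic groups}\label{sec:rigid}
We now prove Theorem \ref{thm:A}. Fix an admissible pair $(G,A)$ and a quasi-isometry $f:\Gamma\to G$. By Theorem \ref{thm:whyte}, we may assume that $f$ is a bi-Lipschitz bijection. Put $\psi=\pi\circ f:\Gamma\to Q$.

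\subsection{The topological completion}
Conjugating left multiplication by $f$ gives an action of $\Gamma$ on $G$ by uniformly bi-Lipschitz bijections. By Theorem \ref{thm:fibre}, this descends to a cobounded quasi-action of $\Gamma$ on $Q$ for which $\psi$ is coarsely equivariant. In particular, $T\subseteq\Gamma$ is bounded if and only if $\psi(T)$ is finite.

By \ref{Q1} and \ref{Q2}, a finite index subgroup $\Gamma^*\leq\Gamma$ quasi-acts on each $Q_i$ with a topological completion $\rho_i:\Gamma^*\to\hat\Gamma_i$. Each $\hat\Gamma_i$ is a non-elementary locally compact hyperbolic group. By \ref{Q3}, we may assume that it has no non-trivial compact normal subgroup.

Let $\rho=(\rho_1,\dots,\rho_k)$, and let $\hat\Gamma$ be the closure of $\rho(\Gamma^*)$ in $\prod_i\hat\Gamma_i$. Then $\rho:\Gamma^*\to\hat\Gamma$ is a topological completion of the quasi-action of $\Gamma^*$ on $Q$. This quasi-action is cobounded, and is quasi-conjugate to the action on $\prod_i\hat\Gamma_i$ by left translations. Hence $\hat\Gamma$ is cocompact in $\prod_i\hat\Gamma_i$.

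We next use amenability of $A$ to describe the Haar measure of $\hat\Gamma$. Let $\mathsf M$ be a right-invariant mean on $A$. For $v\in\ell^\infty(\Gamma)$ with bounded support, define
\[I(v)=\sum_{q\in Q}\mathsf M\big(a\mapsto v(f^{-1}(a\tilde q))\big).\]
The sum is finite and $I$ is a positive linear functional. We have $I(\mathbf 1_T)\leq|\psi(T)|$ and $I(\mathbf 1_{\psi^{-1}(1)})=1$. Functions on $\Gamma^*$ will be extended by zero to $\Gamma$.

\begin{lem}\label{lem:haar}
The functional $I$ is invariant under right translations of $\Gamma$, and $J(u)\coloneqq I(u\circ\rho)$ is a right Haar integral on $C_c(\hat\Gamma)$.
\end{lem}
\begin{proof}
Identify $\Gamma$ with $G$ using $f$. Since $\mathsf M$ is right-invariant, $I$ does not depend on the choice of lifts $\tilde q$. A right translate of a set of lifts is another set of lifts, so $I$ is invariant under right translations of $G$. A right translation of $\Gamma$ is a bijection of $G$ that moves points a bounded distance. It therefore agrees with a right translation of $G$ on each piece of a finite partition, and so preserves $I$.

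Consequently, $J$ is a Radon measure on $\hat\Gamma$ that is right-invariant under a dense subgroup, and hence under $\hat\Gamma$. It remains to check that $J\neq0$. One of the finitely many cosets $\Gamma^*t$ meets $\psi^{-1}(1)$ in a set $T$ with $I(\mathbf 1_T)>0$. Then $Tt^{-1}$ is a bounded subset of $\Gamma^*$, and $J(u)>0$ for any non-negative $u\in C_c(\hat\Gamma)$ equal to $1$ on $\rho(Tt^{-1})$.
\end{proof}

\begin{lem}\label{lem:unimodular}
The groups $\hat\Gamma$ and $\hat\Gamma_1,\dots,\hat\Gamma_k$ are unimodular.
\end{lem}
\begin{proof}
Take $u\in C_c(\hat\Gamma)$ with $0\leq u\leq1$ and $J(u)>0$, and let $T$ be the support of $u\circ\rho$. For $\gamma\in\Gamma^*$, the left translate of $u$ by $\rho(\gamma)$ has integral at most $|\psi(\gamma T)|$. This is bounded independently of $\gamma$, because $\psi$ is coarsely equivariant and $\Gamma$ quasi-acts on $Q$. The modular function of $\hat\Gamma$ is thus bounded on a dense subgroup, so it is trivial.

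A locally compact group with a closed cocompact unimodular subgroup is unimodular. Indeed, the compact quotient carries a non-zero Radon measure that is relatively invariant with respect to the modular function, and its total mass is finite. Hence $\prod_i\hat\Gamma_i$ is unimodular, and so is each factor.
\end{proof}

\subsection{Discretisability}
\begin{prop}\label{prop:td}
The group $\hat\Gamma$ is totally disconnected.
\end{prop}
\begin{proof}
By Lemma \ref{lem:unimodular} and \ref{Q3}, each $\hat\Gamma_i$ has trivial amenable radical, and $\prod_i\hat\Gamma_i=S\times D$ with $S$ a Lie group and $D$ totally disconnected. The identity component $\hat\Gamma^\circ$ is a closed subgroup of $S$, so it is a Lie group. Its solvable radical is normal in $\hat\Gamma$. The projection of this radical to $\hat\Gamma_i$ is normalised by a dense subgroup, so its closure is solvable and normal, and hence trivial. Thus $\hat\Gamma^\circ$ is semisimple. Suppose for a contradiction that it is non-trivial.

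Let $U\leq D$ be a compact open subgroup, and put $O_1=\hat\Gamma\cap(S\times U)$. The projection $\pr:O_1\to S$ is proper. Its image is therefore a Lie group, and $\pr$ is open onto its image. The group $\pr(O_1)/\hat\Gamma^\circ$ is a quotient of the totally disconnected locally compact group $O_1/\hat\Gamma^\circ$, so it is totally disconnected. Hence $\hat\Gamma^\circ$ is open in $\pr(O_1)$. It follows that $O\coloneqq\pr^{-1}(\hat\Gamma^\circ)$ is an open subgroup of $\hat\Gamma$, and $\pr\circ\rho$ maps $\rho^{-1}(O)$ onto a dense subgroup of $\hat\Gamma^\circ$.

By \ref{Q5}, this dense subgroup contains a dense free subgroup. Since $\hat\Gamma^\circ$ is connected and non-abelian, every identity neighbourhood contains two non-commuting elements of that free subgroup. Lifting them, we find $\gamma_1,\gamma_2\in\rho^{-1}(O)$ that freely generate a free group, with $\pr(\rho(\gamma_1))$ and $\pr(\rho(\gamma_2))$ as close to the identity as we wish.

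Fix a non-zero non-negative $u_0\in C_c(\hat\Gamma^\circ)$. Let $u$ equal $u_0\circ\pr$ on $O$ and vanish elsewhere. Then $u\in C_c(\hat\Gamma)$, and we normalise so that $J(u)=1$. The formula $\mathsf N(v)=I(v\cdot(u\circ\rho))$ defines a mean on $\Gamma^*$. By Lemma \ref{lem:haar},
\[|\mathsf N(v(\,\cdot\,\gamma_t))-\mathsf N(v)|\leq\|v\|_\infty\,J\big(|u(\,\cdot\,\rho(\gamma_t)^{-1})-u|\big)\qquad(t=1,2).\]
The last integral tends to zero as $\pr(\rho(\gamma_t))\to1$.

The group $\langle\gamma_1,\gamma_2\rangle$ acts freely on $\Gamma^*$ by right multiplication, so there is an equivariant map $\Gamma^*\to\langle\gamma_1,\gamma_2\rangle$. Pushing $\mathsf N$ forward gives means on the free group of rank two that are arbitrarily close to being invariant under a free basis. A weak-$*$ limit point of these is an invariant mean, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
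By Proposition \ref{prop:td} and van Dantzig's theorem, $\hat\Gamma$ has a compact open subgroup $U$. Put $B=\rho^{-1}(U)$. This subgroup is bounded, and every bounded subset of $\Gamma^*$ meets finitely many of its left cosets. As $\Gamma^*$ has finite index, $B$ is a coarse stabiliser of the quasi-action of $\Gamma$ on $Q$. By \ref{Q4}, $B$ is commensurated and (2) holds. Since $I(\mathbf 1_B)=J(\mathbf 1_U)>0$, a multiple of $I$ restricts to a right-invariant mean on $B$. Thus $B$ is amenable.

We next prove (1). The set $\psi(\gamma B)$ lies uniformly close to $\psi(\gamma)$, so $f(\gamma B)$ lies in a uniform neighbourhood of $f(\gamma)A$. Conversely, if $f(x)\in f(\gamma)A$, then $\psi(x)=\psi(\gamma)$. Hence $\gamma^{-1}x$ lies in a bounded set independent of $x$ and $\gamma$. This set is covered by finitely many left cosets of $B$, each of which is at finite Hausdorff distance from $B$ because $B$ is commensurated. So $x$ is uniformly close to $\gamma B$.

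In particular, $B$ and $A$ are coarsely equivalent in their subspace metrics. If $A$ is finitely generated, then $B$ is coarsely connected and so finitely generated. A coarse equivalence between finitely generated groups is a quasi-isometry of their word metrics, which completes (1).

Finally, the ratio of the two indices in (3) defines a homomorphism $\Gamma\to\bbQ_{>0}$. For $\gamma\in\Gamma^*$, density of $\rho(\Gamma^*)$ identifies it with the ratio of the Haar measures of $U$ and $\rho(\gamma)U\rho(\gamma)^{-1}$. This equals $1$ by Lemma \ref{lem:unimodular}. As $\bbQ_{>0}$ is torsion-free, the homomorphism is trivial on $\Gamma$.
\end{proof}

\subsection{Consequences of Theorems \ref{thm:A} and \ref{thm:B}}
\begin{proof}[Proof of Corollary \ref{cor:C}]
The pairs $(A\times Q,A)$ and $(A'\times Q',A')$ are admissible. By Theorem \ref{thm:B}, a quasi-isometry between the products induces quasi-isometries $A\to A'$ and $Q\to Q'$. The converse in (1) is clear, and (2) is a special case of Theorem \ref{thm:A}.
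\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
If $Q\to\Out(A)$ has infinite kernel, then Theorem \ref{thm:A} applies. Otherwise $\Out(A)$ contains a non-abelian free subgroup, so $A\cong\bbZ^2$ by hypothesis. Since $\GL_2(\bbZ)$ is virtually free, so is $Q$. Thus $G$ acts cocompactly on a locally finite infinite-ended tree with virtually $\bbZ^2$ stabilisers. By \cite[Theorem 2]{MSW03}, every finitely generated group quasi-isometric to $G$ also has such an action. A vertex stabiliser is the required subgroup.
\end{proof}

\begin{rem}\label{rem:Z}
Suppose $A\cong\bbZ$. Then $B$ has an infinite cyclic subgroup $\langle b\rangle$ of finite index. The ratio of indices in Theorem \ref{thm:A}(3) is unchanged when $B$ is replaced by $\langle b\rangle$. So for each $\gamma\in\Gamma$ there is an $n\geq1$ with $\gamma b^n\gamma^{-1}=b^{\pm n}$. A common multiple of these exponents over a finite generating set of $\Gamma$ gives an infinite cyclic normal subgroup whose quotient is quasi-isometric to $Q$. For $k=1$, this is \cite[Theorem A]{Mar22}.
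\end{rem}

\end{document}
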